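\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb E}

\title[Asymptotic freeness at the infinitesimal scale]{Weyl groups of types $A$ and $B$: asymptotic freeness at the infinitesimal scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that free probability predicts the spectra of polynomials in random elements of the Weyl groups of types $A$ and $B$ down to the infinitesimal scale $1/N$, up to a power of $\log N$. Take any self-adjoint matrix-valued polynomial in independent uniform $N\times N$ permutation matrices, or signed permutation matrices. The number of its eigenvalues below $E$ differs from the free prediction by $O(\log^4N)$, uniformly for $E$ away from a finite set. In particular, we obtain eigenvalue rigidity for random lifts of every finite graph. The proof builds the random matrix by a chain of finite rank perturbations, each computed by subordination directly on the real line.
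\end{abstract}

\bigskip

Voiculescu's theorem on asymptotic freeness (see \cite{VDN}) describes the spectra of large independent random matrices to leading order. The next order, $1/N$, is the domain of free probability of type $B$. Biane, Goodman and Nica \cite{BGN} built this theory on the combinatorics of the hyperoctahedral group. Belinschi and Shlyakhtenko \cite{BS} identified it with the derivative of ordinary free probability, and computed type $B$ convolution by means of subordination functions. They pointed to the $1/N$ terms of random matrix laws as natural examples of such derivatives, or \emph{infinitesimal laws}, and asked about links between matrix models and the hyperoctahedral group. Shlyakhtenko \cite{Sh} later showed that finite rank perturbations obey the same calculus.

To say that spectral distributions $\mu_N\to\mu$ have an infinitesimal law is to say that the moments of $N(\mu_N-\mu)$ converge. The corresponding analytic question is whether the \emph{distribution function} of $N(\mu_N-\mu)$ stays of order one, or nearly so. If it does, free probability gives the number of eigenvalues in a half-line almost exactly.

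We answer this question, away from finitely many points, for matrices drawn from the Weyl groups themselves. Let $\sigma_1,\dots,\sigma_r$ be independent and uniform in the symmetric or the hyperoctahedral group, viewed as $N\times N$ matrices. Let $P$ be any self-adjoint $d\times d$ matrix of polynomials in $r$ unitaries and their adjoints, and let $\mu$ be its distribution at free Haar unitaries. We show (Theorem \ref{main}) that there is a finite set $\mathcal E\subset\mathbb R$ such that, for compact $\mathcal K\subset\mathbb R\setminus\mathcal E$ and $D>0$,
$$\sup_{E\in\mathcal K}\Big|\#\{\text{eigenvalues of }P(\sigma_1,\dots,\sigma_r)\text{ in }(-\infty,E]\}-dN\mu((-\infty,E])\Big|\le C\log^4N$$
with probability at least $1-N^{-D}$. Nothing is assumed about $P$. The left side is at least $1/2$ whenever the interior of $\mathcal K$ contains an eigenvalue, so only the logarithmic factor can be improved.

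The convergence $\mu_N\to\mu$ for permutations is due to Nica \cite{Nica}, and strong convergence to Bordenave and Collins \cite{BC}. Chen, Garza-Vargas, Tropp and van Handel \cite{CGTH} control the $1/N$ term for smooth test functions. Results near the scale of the eigenvalue spacing are known for random regular graphs, which correspond to the polynomial $\sum(\sigma_j+\sigma_j^*)$. There the work of Bauerschmidt, Huang and Yau \cite{BHY,HY} led to the rigidity theorem of Huang, McKenzie and Yau \cite{HMY}, with an error of $N^\varepsilon$ eigenvalues, and then to edge and bulk universality \cite{HMY2,OAI}. This is the closest earlier work. To our knowledge no such estimate was available for general random lifts, let alone for general polynomials. For polynomials in Wigner matrices, see Erd\H{o}s, Kr\"uger and Nemish \cite{EKN} and Guionnet, Huang and Wang \cite{GHW}.

Our theorem says nothing at the points of $\mathcal E$, which include the edges and the atoms of $\mu$. For regular graphs, \cite{HMY} does cover the edges. We also do not expect the exponent $4$ to be sharp.

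The proof works at one real energy at a time. We reveal the permutations one entry at a time, and close each loose end with the subordination function of the free model. Each step is a finite rank perturbation, and the subordination equations cancel its first order effect. When $k$ steps remain, the rest has variance about $1/k$. Two points make this work. The linearized dynamics is never expanding, so no stability hypothesis is needed. And a dangerous step can simply be refused, at a cost of $O(1)$ eigenvalues.

Several ingredients are borrowed. Factoring a determinant one column at a time is familiar for Haar unitaries \cite{BHNY}. Closing a graph with infinite trees is a basic device of \cite{BHY}. Non-backtracking weights are used as in \cite{BC}, and our quantity $\Psi$ is a version of the formula in \cite{BBGSS}. Linearization comes from \cite{HT,And}, the algebraicity of Green functions on trees goes back to \cite{Ao}, and Lemma \ref{charts} is a form of the cocycle identity for the Maslov index \cite{LV}.

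There are four sections. Section 1 fixes notations and brings $P$ to a normal form. Section 2 contains the probabilistic estimate, for subordination functions with positive definite imaginary part. In Section 3 we show that, outside a finite set of energies, the general case splits into this one and the case of a spectral gap. Section 4 contains the main theorem and its consequences.

\section{Notations and preliminary results}

Let $N\ge3$, and let $\mathcal G_N$ be either the group of $N\times N$ permutation matrices or that of signed permutation matrices. We write $u=(u_1,u_2,\dots)$ for the generators of a free group acting on its $\ell^2$ space, and $\tau$ for the canonical trace.

A nontrivial reduced word in independent uniform permutations has $o(N)$ fixed points in probability \cite{Nica}. Adding signs does not affect the resulting bound on its trace. Hence the spectral distribution of a self-adjoint matrix polynomial in independent uniform elements of $\mathcal G_N$ converges weakly, in probability, to its distribution at $u$. We refer to this as Nica's theorem.

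For a Hermitian matrix $M$, let $n_-(M)$ and $n_0(M)$ be the numbers of its negative and zero eigenvalues. The operator norm is $\|\cdot\|$ and the Hilbert--Schmidt norm is $\|\cdot\|_2$. We call $M$ \emph{dissipative} if $\Im M=(M-M^*)/2i\ge0$. If $\Im M\ge Y\ge0$ and $G=M^{-1}$, then $-\Im G=G(\Im M)G^*=G^*(\Im M)G$, so
\begin{equation}\label{ward}
GYG^*\le-\Im G,\qquad G^*YG\le-\Im G.
\end{equation}
For an invertible dissipative matrix, $\Arg M$ is the sum of the arguments of its eigenvalues, each taken in $[0,\pi]$. This is a continuous determination of $\arg\det M$.

\begin{lemma}\label{rank}
If $M,M'$ are invertible and dissipative, then $|\Arg M-\Arg M'|\le\pi\rank(M-M')$.
\end{lemma}

\begin{proof}
For $\varepsilon>0$, the function $\det(M+s(M'-M)+i\varepsilon)$ is a polynomial in $s$ of degree at most $\rank(M-M')$, without zeros in $[0,1]$. The argument of each linear factor varies by less than $\pi$ on $[0,1]$. Let $\varepsilon\to0$.
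\end{proof}

Let $V=V_1\oplus\dots\oplus V_m$ be a finite dimensional Hilbert space. Blocks $X_{ts}$ refer to this decomposition, and $\diag X=\bigoplus_tX_{tt}$. For matrices $A,B$ on $V$ and unitaries $U=(U_1,\dots,U_m)$ on a Hilbert space $\mathcal H$, put
$$L_{A,B}(U)=A\otimes1+\Pi(B\otimes1)\Pi^*,\qquad\Pi=\bigoplus_t1_{V_t}\otimes U_t.$$
We write $L_N$ for this matrix when the $U_t$ are independent and uniform in $\mathcal G_N$.

\begin{lemma}\label{lin}
Let $P$ be a self-adjoint $d\times d$ matrix of polynomials in $r$ unitaries and their adjoints. There are a space $V$ with $m=2r+1$, Hermitian matrices $A_0,B$, and an orthogonal projection $J$ of rank $d$ with range in $V_m$, such that the following holds for all $U$. The compression of $L_{A_0+zJ,B}(U)$ to $\ker J\otimes\mathcal H$ is invertible, and its Schur complement is $z-P(\sigma)$, where $\sigma_j=U_{2j-1}U_{2j}^*$. In particular, for $\mathcal H=\mathbb C^N$ and real $E$,
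$$n_-(L_{A_0+EJ,B}(U))=n_-(E-P(\sigma))+cN,$$
with $c$ independent of $N$, $U$ and $E$.
\end{lemma}

\begin{proof}
A self-adjoint matrix polynomial of degree at least two can be written as $P_1+ab+b^*a^*$, with $P_1=P_1^*$, $a$ and $b$ of lower degree. It is then the Schur complement of the last two rows and columns in
$$\begin{pmatrix}P_1&a&b^*\\a^*&0&-1\\b&-1&0\end{pmatrix}.$$
Starting from $-P$ and iterating, we reach a pencil $\alpha_0+\sum_j(\alpha_j\sigma_j+\sigma_j^*\alpha_j^*)$ on a space that we call $V_m$. Let $J$ project onto the original $d$ coordinates.

Take $V_1,\dots,V_{2r}$ to be copies of $V_m$. Let $B$ be $-\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ on each $V_{2j-1}\oplus V_{2j}$ and zero on $V_m$. Let the last block row of $A_0$ be $(\alpha_1,1,\dots,\alpha_r,1,\alpha_0)$, its last block column the adjoint of this row, and its other blocks zero. Eliminating $V_1,\dots,V_{2r}$ gives back the pencil. Each eliminated block is invertible and has equally many positive and negative eigenvalues. This proves the lemma.
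\end{proof}

\begin{definition}\label{pair}
Let $A,B$ be dissipative. A \emph{subordination pair} for $(A,B)$ consists of block diagonal matrices $\Omega,\Omega'$ with positive definite imaginary parts such that
\begin{equation}\label{sub}
\diag(A+\Omega)^{-1}=\diag(B+\Omega')^{-1}=(\Omega+\Omega')^{-1}.
\end{equation}
For $\Lambda\ge2$, the pair is \emph{$\Lambda$-bounded} if $A,B,\Omega,\Omega'$ have norms at most $\Lambda$ and $\Im\Omega,\Im\Omega'\ge\Lambda^{-1}$.
\end{definition}

When $L=L_{A,B}(u)$ is invertible, we set
$$G^A=(\mathrm{id}\otimes\tau)(L^{-1}),\qquad G^B=(\mathrm{id}\otimes\tau)(\Pi^*L^{-1}\Pi).$$

\begin{lemma}\label{exist}
If $\Im A,\Im B\ge\eta$, with $\eta>0$, there is a subordination pair with $G^A=(A+\Omega)^{-1}$ and $G^B=(B+\Omega')^{-1}$. It satisfies $\Im\Omega,\Im\Omega'\ge\eta$ and $\|\Omega\|,\|\Omega'\|\le C(1+\eta^{-1})$, where $C$ depends only on bounds for $\|A\|$ and $\|B\|$.
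\end{lemma}

\begin{proof}
The operator $L$ is a direct sum of copies of an operator on the $m$-regular tree. The edges at each vertex are labelled $1,\dots,m$, and an edge labelled $t$ carries a copy of $V_t$. The vertices are alternately of kinds $A$ and $B$, and each contributes a copy of the corresponding matrix acting on its $m$ edges.

An edge labelled $t$ cuts the tree in two. Sum the contributions of the vertices in the half containing its endpoint of kind $B$. The result has imaginary part at least $\eta$; let $\Omega_t$ be its Schur complement onto the given edge. Define $\Omega'_t$ from the other half. The stated bounds follow. The blocks of $L^{-1}$ at a vertex of kind $A$, at a vertex of kind $B$ and at an edge are $(A+\Omega)^{-1}$, $(B+\Omega')^{-1}$ and $(\Omega_t+\Omega_t')^{-1}$. This gives \eqref{sub}.
\end{proof}

\begin{remark}
{\rm Equations \eqref{sub} are the subordination relations for free convolution with amalgamation over the block diagonal matrices (compare \cite{BMS}). The formula of \cite{BS} for type $B$ convolution, integrated once, says that the first variation of a logarithmic potential is computed at the \emph{unperturbed} subordination functions. This suggests keeping $\Omega$ fixed through a long sequence of finite rank perturbations, which is what we do next.}
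\end{remark}

We shall use Freedman's inequality \cite{Fr}. If a real martingale starts at zero, has increments bounded by $b$ and has predictable quadratic variation at most $s^2$, then its modulus ever exceeds $x$ with probability at most $2\exp(-x^2/(2s^2+2bx))$.

\section{A chain of finite rank perturbations}

\begin{theorem}\label{chain}
For each $D>0$ there is $C=C(D,\dim V)$ with the following property. Suppose the dissipative matrices $A,B$ have a $\Lambda$-bounded subordination pair, and put
$$\Psi=\Arg(A+\Omega)+\Arg(B+\Omega')-\Arg(\Omega+\Omega').$$
Then, with probability at least $1-N^{-D}$, there is an invertible dissipative matrix $M$ such that
$$\rank(M-L_N)\le\Lambda^C\log^4N,\qquad|\Arg M-N\Psi|\le\Lambda^C\log^4N.$$
\end{theorem}

Until the end of the proof, $O(a)$ denotes a quantity of norm at most $\Lambda^Ca$, with $C$ depending only on $D$ and $\dim V$. We discard any $V_t$ equal to zero, and write
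$$F=\Omega+\Omega',\qquad Y=\Im\Omega,\qquad Y'=\Im\Omega',\qquad T=F(B+\Omega')^{-1}F-F.$$
By \eqref{sub}, $\diag T=0$.

\subsection{The construction.}
A \emph{port of type $t$} is a pair $l=(t,i)$, $1\le i\le N$, representing the subspace $V_t\otimes e_i$. A block diagonal matrix acts on this port by its $t$-th block. The matrix $\Pi(B\otimes1)\Pi^*$ is a sum of $N$ copies of $B$, each acting on one port of each type.

Each copy is conjugated by a block diagonal matrix of signs, on which we condition. These signs commute with $\Omega$ and $\Omega'$, so they only conjugate $T$ from one step to the next. They affect none of the estimates, and we omit them.

Start from $M_N=(A+\Omega)\otimes1$, with all ports \emph{active}. At stage $k$ we have an invertible dissipative matrix $M_k$ and $k$ active ports of each type. Put $G=M_k^{-1}$, and let $\Gamma$ be the compression of $G-F^{-1}\otimes1$ to the active ports.

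Reveal the ports $I=(i_1,\dots,i_m)$ of the next copy of $B$. Given the past, they are independent, and $i_t$ is uniform among the active ports of type $t$. The block $\Gamma_{II}$ is a matrix on $V$. We \emph{accept} the step if
$$\|(T\Gamma_{II})^2\|\le1/2,$$
and then $M_{k-1}$ is obtained from $M_k$ by replacing $\Omega$ with $B$ on the ports $I$. Otherwise we \emph{refuse} it, and $M_{k-1}=M_k$. In both cases the ports $I$ cease to be active.

Since $(B+\Omega')F^{-1}T=\Omega-B$, we have
$$1+(B-\Omega)G_{II}=(B+\Omega')F^{-1}(1-T\Gamma_{II}).$$
So $M_{k-1}$ is invertible. Let primes on $\Gamma$, and on $v$ and $y$ below, refer to stage $k-1$. By the resolvent identity, for active $l\notin I$,
\begin{equation}\label{update}
\Gamma'_{ll}=\Gamma_{ll}+\Gamma_{lI}X\Gamma_{Il},\qquad
X=\begin{cases}(1-T\Gamma_{II})^{-1}T&\text{if the step is accepted,}\\0&\text{if it is refused.}\end{cases}
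\end{equation}

\subsection{Deterministic bounds.}
From now on, sums over ports run over the ports active at stage $k$. The matrix $\Im M_k$ dominates $Y$ on these ports, extended by zero. By \eqref{ward}, the compression of $G$ to them has norm at most $\Lambda$. Hence
$$\|\Gamma\|=O(1).$$
Let $\Gamma^\circ$ be $\Gamma$ with the blocks $\Gamma_{ll}$ set to zero, and let $\gamma_l=\|\Gamma_{ll}\|$. With $R=Y'^{1/2}F^{-1}$ and $S=F^{-1}Y'^{1/2}$, define
$$p=S^{-1}\Gamma^\circ Y^{1/2},\qquad q=Y^{1/2}\Gamma^\circ R^{-1},\qquad\alpha=Y^{-1/2}TS,\qquad\beta=RTY^{-1/2}.$$

\begin{lemma}\label{contr}
For each active port $l$ and each type $t$,
$$\sum_jp_{lj}p_{lj}^*\le1+O(\gamma_l),\quad\sum_jq_{jl}^*q_{jl}\le1+O(\gamma_l),\quad\sum_s\alpha_{ts}\alpha_{ts}^*\le1,\quad\sum_s\beta_{st}^*\beta_{st}\le1.$$
\end{lemma}

\begin{proof}
The $(l,l)$ block of the first inequality in \eqref{ward} gives
$$\sum_j\Gamma^\circ_{lj}Y(\Gamma^\circ_{lj})^*\le-\Im G_{ll}-G_{ll}YG_{ll}^*=SS^*+O(\gamma_l),$$
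because $-\Im F^{-1}=F^{-1}(Y+Y')(F^{-1})^*$. This is the bound for $p$.

Apply the same argument to $B+\Omega'$, whose imaginary part dominates $Y'$. The diagonal blocks of its inverse are exactly those of $F^{-1}$, and the other blocks are those of $F^{-1}TF^{-1}$. We get $\sum_sT_{ts}SS^*T_{ts}^*\le Y_t$, which is the bound for $\alpha$. The second inequality in \eqref{ward} gives the bounds for $q$ and $\beta$ in the same way.
\end{proof}

We follow the size and the sum of the diagonal blocks of $\Gamma$:
$$x_l=Y^{1/2}\Gamma_{ll}R^{-1},\qquad v=1+\sum_l\|x_l\|_2^2,\qquad y_t=\sum_{l\text{ of type }t}S^{-1}\Gamma_{ll}R^{-1},\qquad\|y\|=\max_t\|y_t\|.$$
At stage $N$ we have $v=1$ and $y=0$. At all stages $v=O(k)$ and $\|y\|^2=O(kv)$. The two normalizations differ on purpose: each turns Lemma \ref{contr} into a bound with leading constant exactly $1$.

\subsection{One step of the chain.}
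In this subsection $\E$ is the average over $I$, given the past. Put
$$\gamma=\|\Gamma_{II}\|,\qquad\omega=\|\Gamma^\circ_{II}\|,\qquad e=\sum_{s\ne t}\gamma_{i_s}\gamma_{i_t}.$$
If $Q$ is a $k\times k$ matrix of norm $O(1)$ and $i,j$ are independent uniform indices, then
\begin{equation}\label{avg}
\E Q_{ij}=O(1/k),\qquad\E|Q_{ij}|^2=O(1/k).
\end{equation}
Each block row and block column of $\Gamma^\circ$ has Hilbert--Schmidt norm $O(1)$. We also have
\begin{equation}\label{sizes}
\E\omega^2=O(1/k),\qquad\E\gamma^2=O(v/k),\qquad\E e^2=O(v^2/k^2).
\end{equation}

Write $Z=T\Gamma_{II}$. For an accepted step, $X=(1+Z)(1-Z^2)^{-1}T$. For a refused one, $\|Z^2\|>1/2$. So in both cases $X=O(1)$ and $X=(1+Z)T+O(\|Z^2\|)$. Clearly $\|Z^2\|=O(\gamma^2)$. Since $\diag T=0$, we also have $\|Z^2\|=O(\omega+e)$. Therefore
\begin{equation}\label{X}
X=T+T\Gamma_{II}T+O(\gamma^2),\qquad X_{tt}=\rho_t+O(\omega+e),\qquad\rho_t=\sum_{s\ne t}T_{ts}\Gamma_{i_si_s}T_{st}.
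\end{equation}
Note that $\rho_t$ is independent of $i_t$, and that $\E\rho_t=O(\|y\|/k)$.

For every active $l$, put $\xi_l=\Gamma^\circ_{lI}X\Gamma^\circ_{Il}$. By \eqref{update}, $\Gamma'_{ll}=\Gamma_{ll}+\xi_l$ if $l\notin I$. If $l\in I$, then $\xi_l=O(\omega^2)$.

\begin{lemma}\label{vstep}
We have $v'-v=O(1)$, $\E|v'-v|^2=O(v/k)$, and
$$\E(v'-v)\le O\Big(\frac{\sqrt v}{k}+\frac{v^{3/2}}{k^{3/2}}+\frac{\sqrt v\,\|y\|}{k^{3/2}}+\frac{\|y\|^2}{k^2}\Big).$$
\end{lemma}

\begin{proof}
With $\hat\xi_l=Y^{1/2}\xi_lR^{-1}$,
\begin{equation}\label{dv}
v'-v=-\sum_t\|x_{i_t}\|_2^2+2\Re\sum_l\Tr(x_l^*\hat\xi_l)+\sum_l\|\hat\xi_l\|_2^2+O(\omega^2).
\end{equation}
The first term is $O(1)$ and has mean $-(v-1)/k$.

The sum in the second term equals $\Tr(XW_{II})$, where $W=\Gamma^\circ H\Gamma^\circ$ and $H=\bigoplus_lR^{-1}x_l^*Y^{1/2}$. We have $\|W\|=O(1)$ and $\|W\|_2^2=O(v)$. Hence $\E\|W_{i_si_t}\|^2$ is $O(v/k^2)$ for $s\ne t$ and $O(v/k)$ for $s=t$. In particular, the second term is $O(1)$ and has second moment $O(v/k)$. By \eqref{X}, \eqref{sizes} and the independence of $\rho_t$ and $i_t$, its mean is
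$$O\Big(\frac{\sqrt v}k+\sqrt{\frac vk}\,\Big(\frac{\|y\|}k+\frac1{\sqrt k}+\frac vk\Big)\Big).$$

The third term is $O(1)$. To find its mean, write
$$\hat\xi_l=\sum_{t\ne s}w_l^{ts}+\zeta_l,\qquad w_l^{ts}=q_{li_t}\beta_{ts}x_{i_s}\beta_{st}q_{i_tl},$$
where the $w_l^{ts}$ come from the matrices $\rho_t$. By \eqref{X},
$$\zeta_l=O\Big((\omega+e)\sum_t\|q_{li_t}\|\|q_{i_tl}\|+\sum_{t\ne s}\|q_{li_t}\|\|q_{i_sl}\|\Big).$$
For fixed $l$, both $\E\|q_{li_t}\|^2$ and $\E\|q_{i_sl}\|^2$ are $O(1/k)$. Thus
\begin{equation}\label{zeta}
\E\sum_l\|\zeta_l\|_2^2=O(1/k+v^2/k^2).
\end{equation}
Lemma \ref{contr} gives $\|\beta_{st}\|\le1$ and $\|q_{i_tl}\|^2\le1+O(\gamma_l)$. Applying it once more, to the column $i_t$ of $q$, we get
$$\sum_l\|w_l^{ts}\|_2^2\le(1+O(\gamma_{i_t}))\|\beta_{ts}x_{i_s}\|_2^2+O\Big(\|x_{i_s}\|_2^2\sum_l\gamma_l\|q_{li_t}\|^2\Big).$$
Both $\gamma_{i_t}$ and $\sum_l\gamma_l\|q_{li_t}\|^2$ are independent of $i_s$ and have mean $O(\sqrt{v/k})$. Since $\sum_t\beta_{ts}^*\beta_{ts}\le1$, it follows that
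$$\E\sum_{t\ne s}\sum_l\|w_l^{ts}\|_2^2\le\frac{v-1}k+O\big((v/k)^{3/2}\big).$$

It remains to bound $\E\sum_l\Tr((w_l^{ts})^*w_l^{t's'})$ for $(t,s)\ne(t',s')$. If $t=t'$, the ports $i_t,i_s,i_{s'}$ are independent. We may then replace $x_{i_s}$ and $x_{i_{s'}}$ by their means, which gives $O(\|y\|^2/k^2)$. If $t\ne t'$, we use $w_l^{ts}=O(\|q_{li_t}\|\|q_{i_tl}\|)$. This bound has mean $O(1/k)$ and is independent of the one for $t'$, so the sum over $l$ is $O(1/k)$.

In particular, $\E\sum_l\|\sum_{t\ne s}w_l^{ts}\|_2^2=O(v/k)$. Combining these estimates with \eqref{zeta} by the Cauchy--Schwarz inequality gives
$$\E\sum_l\|\hat\xi_l\|_2^2\le\frac{v-1}k+O\Big(\frac{\sqrt v}k+\frac{v^{3/2}}{k^{3/2}}+\frac{\|y\|^2}{k^2}\Big).$$
The leading term cancels the mean of the first term of \eqref{dv}. Finally, the first, third and fourth terms of \eqref{dv} are $O(1)$ and have mean absolute value $O(v/k)$, so their second moments are $O(v/k)$.
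\end{proof}

\begin{lemma}\label{ystep}
We have $y'-y=O(1)$, $\E\|y'-y\|^2=O(v/k)$, and
$$\E(y'-y)=\frac{\mathcal Ly-y}k+O(v/k),$$
where $\mathcal L$ is a linear map, determined by the past, of norm at most $1+O(\sqrt{v/k})$.
\end{lemma}

\begin{proof}
Fix a type $a$. Then
$$y_a'-y_a=-S^{-1}\Gamma_{i_ai_a}R^{-1}+\sum_{t,s}\ \sum_{l\text{ of type }a}S^{-1}\Gamma^\circ_{li_t}X_{ts}\Gamma^\circ_{i_sl}R^{-1}+O(\omega^2).$$
All terms are $O(1)$. The first has mean $-y_a/k$ and second moment $O(v/k)$.

Let $t\ne s$. Each entry of the inner sum is linear in $X_{ts}$. Its coefficients are $(i_s,i_t)$ entries of products of two $k\times k$ matrices of norm $O(1)$. Since $X=T+O(\gamma)$, \eqref{avg} and \eqref{sizes} show that this sum has mean $O(\sqrt v/k)$ and second moment $O(1/k)$.

Let $t=s$. The inner sum is $O(\|X_{tt}\|)=O(\gamma)$, so its second moment is $O(v/k)$. By \eqref{X},
$$X_{tt}=\rho_t+(T\Gamma^\circ_{II}T)_{tt}+O(\gamma^2).$$
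As $T_{tt}=0$, the middle term is independent of $i_t$, and by \eqref{avg} it has mean $O(1/k)$. So only the $\rho_t$ contribute more than $O(v/k)$ to the mean. Their total contribution is $(\mathcal Ly)_a/k$, where
$$(\mathcal Ly)_a=\frac1k\sum_{l\text{ of type }a}\ \sum_t\ \sum_{i\text{ of type }t}p_{li}\Big(\sum_s\alpha_{ts}y_s\beta_{st}\Big)q_{il}.$$
We use the inequality $\|\sum a_jc_jb_j\|\le\|\sum a_ja_j^*\|^{1/2}\max\|c_j\|\,\|\sum b_j^*b_j\|^{1/2}$ twice, together with Lemma \ref{contr}. The bracket has norm at most $\|y\|$, and the term with index $l$ has norm at most $(1+O(\gamma_l))\|y\|$. Averaging over $l$ gives the bound on $\mathcal L$.
\end{proof}

\begin{lemma}\label{astep}
With $c_0=\Arg(B+\Omega')-\Arg F$,
$$\Arg M_{k-1}-\Arg M_k=c_0-\Im\Tr(T\Gamma^\circ_{II})+O(\gamma^2).$$
The indicator of a refusal is $O(\gamma^2)$.
\end{lemma}

\begin{proof}
The last assertion is clear. By Lemma \ref{rank}, all terms of the formula are $O(1)$. So we may assume $\gamma\le\Lambda^{-C}$ for a large $C$. The step is then accepted, and
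$$\Xi=(G_{II})^{-1}-F=-F\Gamma_{II}F+O(\gamma^2)$$
satisfies $\Im(\Omega'+\Xi)\ge Y'/2$. For $0\le s\le1$,
$$\frac{\det((1-s)M_k+sM_{k-1})}{\det M_k}=\frac{\det(\Omega'+\Xi+(1-s)\Omega+sB)}{\det(F+\Xi)},$$
and all the matrices here are dissipative and invertible. Hence the increment of $\Arg$ equals $\Arg(B+\Omega'+\Xi)-\Arg(F+\Xi)$. Expanding to first order in $\Xi$ gives $c_0-\Im\Tr(T\Gamma_{II})+O(\gamma^2)$. Finally, $\Tr(T\Gamma_{II})=\Tr(T\Gamma^\circ_{II})$ because $\diag T=0$.
\end{proof}

\subsection{Proof of Theorem \ref{chain}.}
Let $\ell=\log N$. Let $\kappa$ be a power of $\Lambda$ that is large compared with the implied constants, which will not depend on it. Put
$$v_*=\kappa^2\ell^2,\qquad y_*=\kappa^3\ell^3,\qquad k_*=\kappa^6\ell^4.$$
If $N\le k_*$, take $M=M_N$. Otherwise, stop the chain at the first stage at which $k\le k_*$, or $v>v_*$, or $\|y\|>y_*$.

Consider the martingale parts of the stopped processes $v$, $y$, $\sum\gamma^2$ and $\sum\Tr(T\Gamma^\circ_{II})$. Their increments are $O(1)$, and their predictable variations are $O(\sum_kv_*/k)=O(v_*\ell)$. By Freedman's inequality, with probability at least $1-N^{-D}$ they are all $O(\sqrt{v_*}\,\ell)=O(\kappa\ell^2)$ at all times. We work on this event.

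Summing Lemma \ref{vstep}, we find that up to and including the stopping time
$$v=O\Big(\kappa\ell^2+\frac{v_*^{3/2}}{\sqrt{k_*}}+\frac{\sqrt{v_*}\,y_*}{\sqrt{k_*}}+\frac{y_*^2}{k_*}\Big)=O(\kappa\ell^2).$$
Let $\bar y$ be $y$ minus its martingale part. By Lemma \ref{ystep} and the linearity of $\mathcal L$,
$$\|\bar y'\|\le\big(1+O(\sqrt{v_*}\,k^{-3/2})\big)\|\bar y\|+O\big((\kappa\ell^2+v_*)/k\big).$$
The product of the multiplicative factors is at most $\exp O(\sqrt{v_*/k_*})\le2$. Hence $\|y\|=O(\kappa^2\ell^3)$. For large $\kappa$ these bounds give $v<v_*$ and $\|y\|<y_*$. So the chain stops at $k=\lfloor k_*\rfloor$, and we take $M=M_k$.

By \eqref{avg} and \eqref{sizes}, $\sum\gamma^2=O(v_*\ell)$ and $\sum\Tr(T\Gamma^\circ_{II})=O(\kappa\ell^2)$. Lemma \ref{astep} now gives
$$\Arg M=N\Arg(A+\Omega)+(N-k)c_0+O(v_*\ell)=N\Psi+O(k_*).$$
It also shows that $O(v_*\ell)$ steps were refused. The matrix $M-L_N$ is supported on the ports that are still active or belong to a refused step, so its rank is $O(k_*)$. \qed

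\subsection{Counting eigenvalues.}
We say that Hermitian matrices $A,B$ satisfy the \emph{counting estimate} if there is a real number $c$ with the following property. For every $D>0$ there is $C_D$ such that, for all $N$,
$$\mathbb P\big(|n_-(L_N)-cN|+n_0(L_N)>C_D\log^4N\big)\le N^{-D}.$$

\begin{prop}\label{count}
The counting estimate holds in each of the following cases:
\begin{enumerate}
\item[(a)] $(A,B)$ has a $\Lambda$-bounded subordination pair;
\item[(b)] $\|A\|,\|B\|\le\Lambda$, and $L_{A,B}(u)$ has no spectrum in $(-\Lambda^{-1},\Lambda^{-1})$, where $\Lambda\ge2$.
\end{enumerate}
The constant $C_D$ depends only on $D$, $\Lambda$ and $\dim V$.
\end{prop}

\begin{proof}
(a) Take $M$ from Theorem \ref{chain}. As $M$ is invertible, $n_0(L_N)\le\rank(M-L_N)$. Apply Lemma \ref{rank} to $M+i\varepsilon$ and $L_N+i\varepsilon$. When $\varepsilon\to0$, $\Arg(L_N+i\varepsilon)$ tends to $\pi n_-(L_N)+\frac\pi2n_0(L_N)$. The estimate follows, with $c=\Psi/\pi$.

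(b) Let $f(x)=(\Tr\otimes\tau)\,1_{(-\infty,x)}(L_{A,B}(u))$. Let $h(x,\eta)$ be the Poisson integral of the function $x\mapsto n_-(L_N-x)-Nf(x)$. The Poisson integral of $n_-(L_N-x)$ alone is $\pi^{-1}\Arg(L_N-x+i\eta)$.

For $|x|\le1$ and $0<\eta\le1$, apply Lemma \ref{exist}, Theorem \ref{chain} and Lemma \ref{rank} to $(A+w,B+w)$, where $w=(-x+i\eta)/2$. Letting $N\to\infty$ and using Nica's theorem identifies $\Psi/\pi$ with the Poisson integral of $f$. Hence, for each such $(x,\eta)$,
\begin{equation}\label{harm}
|h(x,\eta)|\le C\eta^{-C}\log^4N
\end{equation}
with probability at least $1-N^{-D-5}$. Deterministically, $|h|\le CN$ and $|\nabla h|\le CN/\eta$. So \eqref{harm} is trivial for $\eta\le1/N$, and a net of mesh $N^{-2}$ makes it uniform, with probability at least $1-N^{-D}$ for large $N$.

Let $\varphi$ be smooth with compact support in $(-1,1)$. Let $\chi$ be smooth, supported in $[0,1)$ and equal to $1$ near $0$. Set
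$$\tilde\varphi(x,\eta)=\chi(\eta)\sum_{j=0}^{j_0}(-1)^j\varphi^{(2j)}(x)\frac{\eta^{2j+1}}{(2j+1)!}.$$
Then $|\Delta\tilde\varphi|\le C'\eta^{2j_0+1}$. For large $j_0$, Green's formula and \eqref{harm} give
$$\Big|\int\varphi(x)\big(n_-(L_N-x)-Nf(x)\big)\,dx\Big|=\Big|\iint h\,\Delta\tilde\varphi\Big|\le C''\log^4N.$$
Take $\varphi\ge0$ of integral one, supported first in $(-\Lambda^{-1},0)$ and then in $(0,\Lambda^{-1})$. As $f$ is constant on these intervals, we get $n_-(L_N)\ge Nf(0)-C''\log^4N$ and $n_-(L_N)+n_0(L_N)\le Nf(0)+C''\log^4N$.
\end{proof}

\section{Subordination on the real line}

For a general polynomial, neither case of Proposition \ref{count} applies. At real energies the subordination functions may have poles, and their imaginary parts are typically nonzero but singular. We deal with both difficulties by passing from matrices to their graphs.

\subsection{Networks and charts.}
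Give $V_t\oplus V_t$ the standard Hermitian form, determined by $[x,x]=\Im(\psi^*\phi)$ for $x=(\psi,\phi)$. A vector or subspace is \emph{neutral} if the form vanishes on it. The symbol $\perp$ refers to the form.

\begin{definition}
A \emph{network} consists of finite dimensional spaces $\Sigma_1,\dots,\Sigma_m$, each with a nondegenerate Hermitian form of signature zero, and two maximal neutral subspaces $\mathcal A,\mathcal B$ of the orthogonal sum $\Sigma=\bigoplus\Sigma_t$. A \emph{chart} is a family of isometries $\Sigma_t\cong V_t\oplus V_t$ under which
\begin{equation}\label{graphs}
\mathcal A=\{(\psi,A\psi):\psi\in V\},\qquad\mathcal B=\{(\psi,-B\psi):\psi\in V\}
\end{equation}
for some matrices $A,B$. These matrices are then Hermitian.
\end{definition}

Let $\Pi$ act on $\Sigma_t\otimes\mathcal H$ by $1\otimes U_t$. In any chart, the kernel of $L_{A,B}(U)$ is isomorphic to the intersection of $\mathcal A\otimes\mathcal H$ and $\Pi(\mathcal B\otimes\mathcal H)$. The operator is invertible exactly when these two subspaces are complementary.

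\begin{lemma}\label{charts}
Every network has a chart. For $U$ of size $N$, a change of chart preserves $n_0(L_{A,B}(U))$ and changes $n_-(L_{A,B}(U))$ by $cN$, with $c$ independent of $N$ and $U$.
\end{lemma}

\begin{proof}
The \emph{vertical} $\{\psi=0\}$ of a chart is a block diagonal maximal neutral subspace transversal to $\mathcal A$ and $\mathcal B$. Conversely, every such subspace is the vertical of a chart. Fix a block diagonal splitting of $\Sigma$ into orthogonal positive and negative parts. Maximal neutral subspaces are then the graphs of unitaries between these parts. Multiplying a block diagonal unitary by a generic phase makes its graph transversal to any finite list of such subspaces. So charts exist, and it suffices to compare two charts with transversal verticals.

A change of chart that keeps the vertical replaces $(A,B)$ by $(g^*Ag+H,\,g^*Bg-H)$, with $g$ and $H$ block diagonal. This preserves $n_-$. After such changes, our two charts are related by $(\psi,\phi)\mapsto(\phi,-\psi)$, which replaces $(A,B)$ by $(-A^{-1},-B^{-1})$. Put $\mathbf A=A\otimes1$ and $\mathbf B=\Pi(B\otimes1)\Pi^*$. Computing $n_-$ of
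$$\begin{pmatrix}\mathbf A&0&1\\0&\mathbf B&1\\1&1&0\end{pmatrix}$$
by Schur complements in two ways, we obtain
$$N\dim V+n_-(\mathbf A+\mathbf B)=Nn_-(A)+Nn_-(B)+n_-(-\mathbf A^{-1}-\mathbf B^{-1}).$$
The assertion about $n_0$ was noted above.
\end{proof}

\begin{definition}
A \emph{polarization} of a network consists of decompositions $\Sigma_t=\Sigma_t^+\oplus\Sigma_t^-$, not necessarily orthogonal, and an operator $\theta$ on $\Sigma$, with the following properties. The form is nonnegative on $\Sigma^+=\bigoplus\Sigma_t^+$ and nonpositive on $\Sigma^-=\bigoplus\Sigma_t^-$, and
\begin{equation}\label{pol}
\theta\Sigma^\pm\subset\Sigma^\mp,\qquad\diag\theta=0,\qquad\mathcal A=(1+\theta)\Sigma^+,\qquad\mathcal B=(1+\theta)\Sigma^-.
\end{equation}
For a path $\pi=(t_0,\dots,t_n)$, write $\theta_\pi=\theta_{t_nt_{n-1}}\cdots\theta_{t_1t_0}$. The polarization is \emph{regular} if every neutral vector $x$ of $\Sigma_t^+$ or $\Sigma_t^-$ satisfies $\sum_\pi\|\theta_\pi x\|^2<\infty$, the sum being over all paths starting at $t$.
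\end{definition}

This is the geometric form of Definition \ref{pair}. Indeed, let $A,B$ be dissipative, and let $\Omega,\Omega'$ be block diagonal with positive definite imaginary parts. Define $\mathcal A,\mathcal B$ by \eqref{graphs}, and put
\begin{equation}\label{pm}
\Sigma^+=\{(\psi,\Omega'\psi)\},\qquad\Sigma^-=\{(\psi,-\Omega\psi)\}.
\end{equation}
There is a unique $\theta$ satisfying the first, third and fourth relations of \eqref{pol}. On first coordinates it acts by $(A+\Omega)^{-1}F-1$ on $\Sigma^+$, and by $(B+\Omega')^{-1}F-1$ on $\Sigma^-$. Thus $\diag\theta=0$ is equivalent to \eqref{sub}.

\subsection{Regular energies.}
Fix $P$, and let $A_0,B,J$ be as in Lemma \ref{lin}. Let $\mu$ be the distribution of $P(u)$ with respect to $d^{-1}\Tr\otimes\tau$. For real $E$, let $\mathcal N(E)$ be the network defined by $(A_0+EJ,B)$ through \eqref{graphs}.

\begin{prop}\label{regular}
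Outside a finite subset of $\mathbb R$, the network $\mathcal N(E)$ has a regular polarization which depends continuously and semialgebraically on $E$, and $\mu$ has a real analytic density.
\end{prop}

\begin{proof}
Let $G^A(z,w)$ and $G^B(z,w)$ be associated with the pair $(A_0+zJ+w,\,B+w)$. They are holomorphic on the open set where the corresponding operator $L(u)$ is invertible. This set contains $\{\Im z\ge0,\ \Im w>0\}$. By Lemma \ref{lin}, it also contains $\{\Im z>0,\ w=0\}$.

Their entries are algebraic functions. Indeed, write $A$ for $A_0+zJ+w$ and $\hat t$ for the indices other than $t$. The pair of Lemma \ref{exist} solves
$$\Omega'_t=A_{tt}-A_{t\hat t}\big((A+\Omega)_{\hat t\hat t}\big)^{-1}A_{\hat tt},$$
and the symmetric equation for $\Omega_t$. The derivatives of the right sides with respect to $(\Omega,\Omega')$ are of order $(\Im w)^{-2}$. So for large $\Im w$ the pair is a nondegenerate solution of a rational system, hence algebraic in $(z,w)$.

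We claim that, for all but finitely many real $E$, an entry $f$ extends holomorphically from $\{\Im z>0,\ \Im w>0\}$ to a neighbourhood of $(E,0)$. Take an irreducible polynomial equation for $f$. Write the product of its leading coefficient and discriminant as $w^n\Delta(z,w)$, with $\Delta(z,0)\not\equiv0$. If $\Delta(E,0)\ne0$, choose discs $\mathbb D$ about $E$ and $\mathbb D'$ about $0$ with $\Delta\ne0$ on $\mathbb D\times\mathbb D'$. Then $f$ continues along all paths in $\mathbb D\times(\mathbb D'\setminus\{0\})$. It is holomorphic near $(z_1,0)$ when $z_1\in\mathbb D$ and $\Im z_1>0$, so its monodromy is trivial. Its Laurent coefficients of negative order in $w$ vanish near $z_1$, hence on $\mathbb D$. This proves the claim.

Since $\Tr(JG^A(z,0))/d$ is the Cauchy transform of $\mu$, the assertion about $\mu$ follows.

For $\Im w>0$, define $\Sigma^\pm$ and $\theta$ by \eqref{pm}. The projections $Q^A$ onto $\mathcal A$ along $\Sigma^-$, and $Q^B$ onto $\mathcal B$ along $\Sigma^+$, send $(\psi,\phi)$ to the vectors of $\mathcal A$ and $\mathcal B$ with first coordinates
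$$\psi+G^A(\phi-A\psi)\qquad\text{and}\qquad\psi-G^B(\phi+(B+w)\psi).$$
So they too extend holomorphically to $(E,0)$. Let $Q$ be the projection onto $\Sigma^+$ along $\Sigma^-$. Then $Q^A=(1+\theta)Q$ and $Q^B=(1+\theta)(1-Q)$, so
$$Q=\diag Q^A,\qquad\theta=Q^A+Q^B-1.$$
Hence $Q$ and $\theta$ extend as well. At $w=0$ they define a polarization of $\mathcal N(E)$. Their entries there are analytic and algebraic in $E$, hence semialgebraic.

It remains to check regularity. Take $z=E$ and $w=i\eta$, with $0<\eta\le1$. The form equals $\eta\|\psi\|^2$ on $\mathcal A$ and $-\eta\|\psi\|^2$ on $\mathcal B$. For $x\in\Sigma_t^\pm$, the vector $\theta x$ has no component in $\Sigma_t$. Evaluating the form on $x+\theta x$ therefore gives
$$|[x,x]|\ge\sum_s|[\theta_{st}x,\theta_{st}x]|+c\eta\|x\|^2,$$
with $c>0$ independent of $\eta$. By iteration, $|[x,x]|\ge c\eta\sum_\pi\|\theta_\pi x\|^2$.

Now let $x_0\in\Sigma_t^\pm$ be neutral at $\eta=0$. Apply this bound to $x=Qx_0$ or $x=(1-Q)x_0$, according to the sign. Then $[x,x]$ is smooth in $\eta$ and vanishes at $\eta=0$. So the sums $\sum_\pi\|\theta_\pi x\|^2$ stay bounded as $\eta\to0$, and Fatou's lemma concludes the proof.
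\end{proof}

\subsection{Splitting a network.}

\begin{prop}\label{split}
Let $\mathcal N$ be a network with a regular polarization. There are block diagonal isometries $g_s$ of $\Sigma$, continuous in $s>0$, such that $g_s\mathcal N$ converges as $s\to0$ to an orthogonal direct sum $\mathcal N_o\oplus\mathcal N_c$. In any chart, $\mathcal N_o$ has a subordination pair, and the operator $L_{A,B}(u)$ of $\mathcal N_c$ is invertible.
\end{prop}

\begin{proof}
Let $\mathcal R^\pm$ be the set of neutral vectors of $\Sigma^\pm$. As the form is semidefinite on $\Sigma^\pm$, this is a subspace orthogonal to $\Sigma^\pm$. Put
$$\mathcal R=\mathcal R^+\oplus\mathcal R^-,\qquad\mathcal Z=\mathcal R\cap\mathcal R^\perp.$$
Call a subspace \emph{adapted} if it is invariant under $\theta$ and is the sum of its intersections with the spaces $\Sigma_t^\pm$.

If $x\in\Sigma_t^\pm$ is neutral, then $0=[x+\theta x,x+\theta x]=[\theta x,\theta x]$. So $\mathcal R$ is adapted. Next,
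\begin{equation}\label{skew}
[\theta x,x_0]=-[x,\theta x_0]\qquad(x\in\Sigma,\ x_0\in\mathcal R).
\end{equation}
If $x$ and $x_0$ both lie in $\Sigma^+$, or both in $\Sigma^-$, this follows by expanding $[x+\theta x,x_0+\theta x_0]=0$. If they lie on opposite sides, both terms vanish. Thus $\mathcal R^\perp$ is invariant under $\theta$. It splits along the $\Sigma_t^\pm$ because $\mathcal R^\pm\perp\Sigma^\pm$. So $\mathcal R^\perp$, $\mathcal Z$ and $\mathcal Z^\perp=\mathcal R+\mathcal R^\perp$ are adapted.

Choose a block diagonal neutral complement $\mathcal Z'$ of $\mathcal Z^\perp$. This identifies $\Sigma$ isometrically with $\Sigma_o\oplus\Sigma_c$, where
$$\Sigma_o=\mathcal R^\perp/\mathcal Z,\qquad\Sigma_c=\mathcal Z\oplus(\mathcal R/\mathcal Z)\oplus(\Sigma/\mathcal Z^\perp).$$
Each of these four pieces inherits a decomposition indexed by $t$ and $\pm$, and an operator $\theta$ with zero diagonal blocks. For each $t$, the form on the $t$-th part of $\mathcal R/\mathcal Z$ is nondegenerate, and this space is spanned by two neutral subspaces. So its signature is zero. The same then holds for the $t$-th parts of $\Sigma_c$ and $\Sigma_o$.

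Let $g_s$ be $s$ on $\mathcal Z$, $s^{-1}$ on $\mathcal Z'$, and the identity on $(\mathcal Z\oplus\mathcal Z')^\perp$. As $s\to0$, the image of any subspace under $g_s$ converges to its associated graded subspace for the filtration $\mathcal Z\subset\mathcal Z^\perp\subset\Sigma$. The filtration is adapted, so for $x\in\Sigma^\pm$ the vector $x+\theta x$ lies in one of its terms exactly when $x$ does. Hence, with the induced operators $\theta$,
$$g_s\mathcal A\to(1+\theta)\Sigma_o^+\oplus(1+\theta)\Sigma_c^+,\qquad g_s\mathcal B\to(1+\theta)\Sigma_o^-\oplus(1+\theta)\Sigma_c^-.$$
The limits are maximal neutral, and therefore so are their summands. This defines the polarized networks $\mathcal N_o$ and $\mathcal N_c$.

A neutral vector of $\mathcal R^\perp\cap\Sigma^\pm$ lies in $\mathcal Z$. So the form is definite on $\Sigma_o^+$ and on $\Sigma_o^-$, and each has half the dimension in every block. In any chart, these subspaces therefore have the form \eqref{pm}, with $\Im\Omega$ and $\Im\Omega'$ positive definite. Since $\diag\theta=0$, this is a subordination pair.

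On $\mathcal R$, let $a_n$ be the sum of $\|\theta_\pi\|_2^2$ over all paths of length $n$. The sequence $a_n$ is submultiplicative, and it is summable by regularity. So it decays exponentially. The same decay holds on $\mathcal Z$ and on $\mathcal R/\mathcal Z$. It also holds on $\Sigma/\mathcal Z^\perp$, because by \eqref{skew} the operator $\theta$ there is minus the adjoint of $\theta|_{\mathcal Z}$.

Now take $U=u$, and put $\mathbf a=\theta|_{\Sigma_c^+}\otimes1$ and $\mathbf b=\Pi(\theta|_{\Sigma_c^-}\otimes1)\Pi^*$. The two subspaces associated with $\mathcal N_c$ are the graphs of $\mathbf a$ and $\mathbf b$. They are complementary if $1-\mathbf{ab}$ is invertible. Each block of $(\mathbf{ab})^n$ is a sum of terms $\theta_\pi\otimes w_\pi$ over paths of length $2n$. Since $\diag\theta=0$, the nonzero terms involve distinct reduced words $w_\pi$ of length $2n$.

Haagerup's inequality \cite{Ha} bounds the norm of a linear combination of reduced words of length $2n$ by $2n+1$ times the $\ell^2$ norm of its coefficients. Applied entrywise, it shows that $\|(\mathbf{ab})^n\|$ decays exponentially. Thus $1-\mathbf{ab}$ is invertible.
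\end{proof}

\section{The spectral distribution of a polynomial}

We can now prove the main result.

\begin{theorem}\label{main}
Let $P$ be a self-adjoint $d\times d$ matrix of polynomials in $r$ unitaries and their adjoints, and let $\mu$ be its distribution at free Haar unitaries. There is a finite set $\mathcal E\subset\mathbb R$, depending only on $P$, with the following property. Let $\sigma_1,\dots,\sigma_r$ be independent and uniform in $\mathcal G_N$, and let $\mu_N$ be the empirical spectral distribution of $P(\sigma_1,\dots,\sigma_r)$. For every compact $\mathcal K\subset\mathbb R\setminus\mathcal E$ and every $D>0$, there is $C$ such that for all $N\ge3$
$$\mathbb P\Big(\sup_{E\in\mathcal K}\big|\mu_N((-\infty,E])-\mu((-\infty,E])\big|>\frac{C\log^4N}N\Big)\le N^{-D}.$$
\end{theorem}

\begin{proof}
If the $U_t$ are independent and uniform in $\mathcal G_N$, so are the $\sigma_j=U_{2j-1}U_{2j}^*$. We may therefore use the model of Lemma \ref{lin}.

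For the polarization of Proposition \ref{regular}, the dimensions of $\mathcal R\cap\Sigma_t^\pm$ and $\mathcal Z\cap\Sigma_t^\pm$ are semialgebraic functions of $E$. So they have finitely many jumps. Let $\mathcal E$ consist of these jumps and the exceptional points of Proposition \ref{regular}.

Fix $E\notin\mathcal E$, and apply Proposition \ref{split} to $\mathcal N(E)$. Choose charts for $\mathcal N_o$ and $\mathcal N_c$, and let $L^0=L^o\oplus L^c$ be the resulting random matrix. By Proposition \ref{count}, both summands satisfy the counting estimate. Hence so does $L^0$.

There is a deterministic $s_0>0$ such that the same chart is a chart for $g_s\mathcal N(E)$ when $0<s\le s_0$. Let $L^s$ be the corresponding matrix. It is continuous in $s\in[0,s_0]$. For $s>0$, the network $g_s\mathcal N(E)$ is isomorphic to $\mathcal N(E)$. By Lemma \ref{charts}, $n_0(L^s)$ is constant on $(0,s_0]$, and therefore so is $n_-(L^s)$. Letting $s\to0$ gives
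$$n_-(L^0)\le n_-(L^{s_0})\le n_-(L^0)+n_0(L^0).$$
By Lemmas \ref{lin} and \ref{charts}, $n_-(L^{s_0})$ differs from
$$n_-(E-P(\sigma))=dN\mu_N((E,\infty))$$
by a deterministic multiple of $N$. So there is a number $c(E)$, independent of $N$, such that
\begin{equation}\label{point}
\mathbb P\big(|\mu_N((-\infty,E])-c(E)|>C_DN^{-1}\log^4N\big)\le N^{-D}
\end{equation}
for all $D$ and $N$. As $\mu$ has no atom at $E$, Nica's theorem forces $c(E)=\mu((-\infty,E])$.

The constant $C_D$ is locally bounded in $E$. Indeed, near a point outside $\mathcal E$ the subspaces $\mathcal R$ and $\mathcal Z$ have constant dimensions and vary continuously. We can choose $\mathcal Z'$ and the two charts continuously there. The subordination pair of $\mathcal N_o$ and the operator $L_{A,B}(u)$ of $\mathcal N_c$ then vary continuously in norm. So a single $\Lambda$ serves in Proposition \ref{count} on a neighbourhood.

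Finally, enlarge $\mathcal K$ to a finite union of compact intervals disjoint from $\mathcal E$. Apply \eqref{point}, with $D+2$ in place of $D$, on a grid of mesh at most $1/N$ that contains their endpoints. The density of $\mu$ is bounded on these intervals, and distribution functions are monotone. This proves the theorem for large $N$. Increasing $C$ takes care of the remaining values.
\end{proof}

\begin{corollary}\label{cons}
Let $\lambda_1\le\dots\le\lambda_{dN}$ be the eigenvalues of $P(\sigma_1,\dots,\sigma_r)$. Let $\mathcal K$ be a compact interval disjoint from $\mathcal E$, and let $D>0$. There is $C$ such that, with probability at least $1-N^{-D}$:
\begin{enumerate}
\item[(a)] every interval $I\subset\mathcal K$ contains $dN\mu(I)$ eigenvalues, up to an error of at most $C\log^4N$;
\item[(b)] $|N\int f\,d(\mu_N-\mu)|\le C\|f'\|_{L^1}\log^4N$ for every absolutely continuous $f$ with $f'$ supported in $\mathcal K$;
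\item[(c)] if the density of $\mu$ is positive on $\mathcal K$, then $|\lambda_j-\bar\lambda_j|\le CN^{-1}\log^4N$ whenever $\bar\lambda_j\in\mathcal K$ and $\mu((-\infty,\bar\lambda_j])=j/(dN)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} on a slightly larger interval. Then (a) follows by subtraction, (b) by integration by parts, and (c) by inverting the distribution function.
\end{proof}

Part (b) is the analytic statement announced in the introduction. Away from $\mathcal E$, the difference quotient $N(\mu_N-\mu)$ is the derivative of a function bounded by $C\log^4N$.

\begin{example}
{\rm Take a finite connected graph with vertices $1,\dots,d$ and edges $a_jb_j$, $1\le j\le r$. Loops and multiple edges are allowed. Give the edges complex weights $c_j$ and the vertices real potentials $h_a$. With matrix units $e_{ab}$, put
$$P=\sum_ah_ae_{aa}\otimes1+\sum_j\big(c_je_{a_jb_j}\otimes u_j+\bar c_je_{b_ja_j}\otimes u_j^*\big).$$
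For the symmetric group, $P(\sigma)$ is the weighted adjacency matrix of a uniformly random $N$-sheeted lift. For the hyperoctahedral group, it is that of a randomly signed lift. The measure $\mu$ is the density of states of the universal cover. Thus Corollary \ref{cons} gives a local law and rigidity, with errors of $O(\log^4N)$ eigenvalues, for random lifts of every finite graph. A bouquet of $r$ loops gives the permutation model of a random $2r$-regular graph, with $\mu$ the Kesten--McKay law.}
\end{example}

\end{document}
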